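# Refining Lagrange's four-square theorem by linear patterns of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Z.-W. Sun asked which conditions can be imposed on linear forms in the variables of $n=x^2+y^2+z^2+w^2$. We show that arbitrarily many linear forms can be required to be prime at the same time. If the forms span a space of dimension two, we prove the Hardy–Littlewood asymptotic formula for every large admissible $n$. If their coefficient vectors lie in two orthogonal planes, we prove that every large admissible $n$ has such a representation; this contains the recent theorem on sums of four squares of primes. For example, every large $n$ with $4\nmid n$ has a representation in positive integers for which $x,x+y,\dots,x+(k-1)y$ are all prime. We also pose some conjectures.

2020 *Mathematics Subject Classification.* Primary 11E25, 11P32; Secondary 11B30, 11N36.

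## 1. Introduction

For $\mathbf x=(x,y,z,w)$ put $|\mathbf x|^2=x^2+y^2+z^2+w^2$, and let
$$S(n)=\{\mathbf x\in\mathbb Z^4:\ |\mathbf x|^2=n\}.$$
Lagrange proved that $S(n)\ne\emptyset$ for all $n\ge0$. Sun [S] found that $S(n)$ always contains points at which certain polynomials are squares, and conjectured that $x+3y+5z$ can be made a square with nonnegative variables. This was confirmed in [MT] and [MRT]. One linear condition leaves a ternary quadratic form. Two leave only a binary form, and the problem becomes much harder. (A result with two square conditions is announced in [He]; we do not use it.)

Here we allow any number of linear conditions, with primes in place of squares. Without the equation $|\mathbf x|^2=n$, this is the problem solved by Green, Tao and Ziegler [GT, GTZ]. Much less is known on $S(n)$. Greaves [Gr] showed that two of the variables can be prime, and Plaksin [P] obtained the asymptotic formula. Koval'chik [K] extended it to sums of two binary forms. Brüdern and Fouvry [BF] treated four almost primes. Recently Green and Peluse [GP], and independently Ding, Li, Liu, Sun and Zhao [DLLSZ], showed that all four variables can be prime when $n\equiv4\pmod{24}$ is large. Their method gives no asymptotic formula.

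*Definition* 1.1. A *linear system* is a list of forms $L_j(\mathbf x)=\mathbf a_j\cdot\mathbf x$ $(1\le j\le k)$ whose coefficient vectors $\mathbf a_j\in\mathbb Z^4$ are nonzero and pairwise non-proportional. Put
$$\beta_p(n)=\Big(1-\frac1p\Big)^{-k}\lim_{t\to\infty}p^{-3t}\,\#\{\mathbf x\bmod p^t:\ |\mathbf x|^2\equiv n,\ p\nmid L_1(\mathbf x)\cdots L_k(\mathbf x)\}$$
and $\mathfrak S(n)=\prod_p\beta_p(n)$. We call $n$ *admissible* if $\beta_p(n)>0$ for all $p$. The system is *prime-suitable* if, for each nonempty open cone in $\mathbb R^4$ on which all the $L_j$ are positive, and each sufficiently large admissible $n$, some point of $S(n)$ in the cone makes all the $L_j$ prime.

The vectors counted are primitive, so the limit is attained at $t=1$ for odd $p$ and at $t=3$ for $p=2$. For large $p$ the congruence $|\mathbf x|^2\equiv n\pmod p$ has $p^3+1_{p\mid n}p^2-p$ solutions. Of these, $p^2+O(p)$ lie on each hyperplane $L_j=0$, and $O(p)$ lie on any two. Hence
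$$\beta_p(n)=1+1_{p\mid n}\,p^{-1}+O(p^{-2}),\qquad\text{and}\qquad \mathfrak S(n)\gg1\ \text{ for admissible }n.\tag{1.1}$$

Let $\Lambda$ be the von Mangoldt function, and let $\sigma$ be the uniform probability measure on the unit sphere $S^3$.

**Theorem 1.1.** *Let $L_1,\dots,L_k$ be a linear system whose coefficient vectors span a plane. Let $\Omega\subseteq S^3$ have boundary of measure zero, with all the $L_j$ positive on $\Omega$. As $n\to\infty$ through admissible integers,*
$$\sum_{\mathbf x\in S(n),\ \mathbf x/\sqrt n\in\Omega}\ \prod_{j=1}^k\Lambda(L_j(\mathbf x))=(\sigma(\Omega)+o(1))\,\pi^2\mathfrak S(n)\,n.$$

*Remark* 1.1. We know of no earlier asymptotic formula on $S(n)$, valid for every large admissible $n$, with three or more prime conditions. For forms in $x$ and $y$, the theorem evaluates linear patterns of primes against $r(n-x^2-y^2)$, where $r$ counts representations as a sum of two squares. Matthiesen [Ma] and Bienvenu [Bi] treated $r$ at *linear* arguments.

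The Cauchy–Schwarz arguments behind [GT] need translations, and a sphere contains no lines. We replace the two free variables by a divisor $d$ of $n-x^2-y^2$. The resulting congruence is invariant under translation by $d\mathbb Z^2$. For $d$ near $\sqrt n$ these translations are too long, so we remove a prime factor from $d$ and exploit cancellation in that prime.

**Theorem 1.2.** *Let $\Pi$ be a plane in $\mathbb Q^4$. Every linear system whose coefficient vectors lie in $\Pi\cup\Pi^\perp$ is prime-suitable.*

*Remark* 1.2. The system $x,y,z,w$ gives the theorem of [GP] and [DLLSZ]. The proof of Theorem 1.2 rests on their idea of averaging over many elements of the same norm. We adapt it to an arbitrary plane and any number of forms. Theorem 1.1 does not use this idea.

**Theorem 1.3.** *Fix $k\ge2$, and let $n$ be sufficiently large.*

(i) *If $4\nmid n$, there are $\gg n/(\log n)^k$ representations $n=x^2+y^2+z^2+w^2$ in positive integers with $x,x+y,\dots,x+(k-1)y$ all prime.*

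(ii) *If $n$ is odd, the same holds for the forms $x+3y+5z+jw$ $(0\le j<k)$.*

(iii) *If $n\equiv4\pmod{24}$, then $n=p_1^2+p_2^2+p_3^2+p_4^2$, where each of the pairs $(p_1,p_2)$ and $(p_3,p_4)$ begins an increasing four-term arithmetic progression of primes.*

Section 2 is devoted to Theorem 1.1, and Section 3 to Theorems 1.2–1.3. In Section 4 we state what remains open.

## 2. Proof of Theorem 1.1

Put $N=\sqrt n$, $\mathcal L=\log N$ and $\mathcal L_2=\log\mathcal L$. Let $X=C_0N$ with $C_0$ a large constant, and put $Q=\exp((\log X)^{1/10})$. Implied constants may depend on all fixed data. The letter $C$ denotes constants, not always the same, which do not depend on the parameter $A$ introduced below. We write $\mathbb E$ for an average, $\tau$ for the divisor function, and $e(t)=e^{2\pi it}$.

Let $\Lambda_D(t)=\prod_{p<D}(1-1/p)^{-1}$ if $t\ge1$ has no prime factor below $D$, and $\Lambda_D(t)=0$ otherwise.

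From now on we redefine $\Lambda$ to vanish except at primes greater than $\sqrt N$. This alters $O(\sqrt N)$ values in $[1,X]$. It changes each Gowers norm $U^s[X]$ by $O(N^{-c})$ for some $c>0$. It changes the sum in Theorem 1.1 by $O(N^{3/2+\varepsilon})$, because a hyperplane $L_j=t$ contains $O(N^{1+\varepsilon})$ points of $S(n)$.

**Lemma 2.1.** *Fix $s\ge2$.*

(i) *For every fixed $B$ we have $\|\Lambda-\Lambda_Q\|_{U^s[X]}\ll\mathcal L^{-B}$.*

(ii) *For some fixed $c>0$ there are $T\in[\mathcal L^c,\mathcal L^{1/10}]$ and a function $\Lambda^*$ with $0\le\Lambda^*\le2\Lambda_Q$ such that*
$$\Lambda^*(t)\gg e^{-T}\Lambda_Q(t)\quad(t\ge2),\qquad \|\Lambda-\Lambda^*\|_{U^s[X]}\ll e^{-T^2}.$$

*Proof.* If there is an exceptional real character $\chi_1$ of conductor $q_1<Q$, with Siegel zero $\beta>1-c_0/\log Q$, put $\widetilde\Lambda(t)=\Lambda_Q(t)(1-\chi_1(t)t^{\beta-1})$. Otherwise put $\widetilde\Lambda=\Lambda_Q$ and $q_1=\infty$. For some $c_1\in(0,1/10)$,
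$$\|\Lambda-\widetilde\Lambda\|_{U^s[X]}\ll\exp(-\mathcal L^{c_1}),\qquad\|\widetilde\Lambda-\Lambda_Q\|_{U^s[X]}\ll q_1^{-c_1}.$$
The first bound is due to Leng [Le], using [LSS]; see also [MTW, Proposition 4.6]. The second is [TT, Theorem 2.5]. Siegel's theorem gives $q_1\gg\mathcal L^B$ for every $B$, and (i) follows.

Let $T_0=\mathcal L^{c_1/3}$. If $q_1\le e^{T_0}$, take $\Lambda^*=\widetilde\Lambda$ and $T=T_0$, and use $1-\beta\gg1/q_1$. Otherwise take $\Lambda^*=\Lambda_Q$ and $T=T_0^{1/3}$. ∎

**Lemma 2.2.** (i) *Let $G,f_1,\dots,f_r$ be real functions of $\mathbf h\in\{1,\dots,H\}^r$, where $|f_j|\le1$ and $f_j$ does not depend on $h_j$. Then*
$$\big|\mathbb E_{\mathbf h}\,Gf_1\cdots f_r\big|^{2^r}\le\mathbb E_{\mathbf h^0,\mathbf h^1}\prod_{\epsilon\in\{0,1\}^r}G(h_1^{\epsilon_1},\dots,h_r^{\epsilon_r}).$$

(ii) *Let $\psi_0,\dots,\psi_r$ $(r\ge2)$ be integral linear forms on $\mathbb Z^2$ whose pairwise determinants are nonzero and less than $X$ in absolute value. Let $\mathcal B$ be a product of two arithmetic progressions in $[-X,X]$ on which all $|\psi_i|\le X$. If $|f_i|\le1$ and $f_0$ is supported in $[1,X]$, then*
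$$\sum_{\mathbf y\in\mathcal B}\prod_{i=0}^rf_i(\psi_i(\mathbf y))\ll X^2\mathcal L^2\|f_0\|_{U^r[X]}.$$

*Proof.* Part (i) is the box inequality, obtained by applying Cauchy–Schwarz once in each variable [GT, Appendix B].

For (ii), work modulo a prime $p\in(2^{r+1}X,2^{r+2}X)$. The forms stay pairwise independent. The Fourier coefficients of $1_{\mathcal B}$ have $\ell^1$-norm $O(\mathcal L^2)$, and each character of $\mathbb F_p^2$ can be absorbed into $f_1$ and $f_2$. The generalized von Neumann inequality bounds each resulting average by $\|f_0\|_{U^r(\mathbb F_p)}\ll\|f_0\|_{U^r[X]}$. ∎

**Lemma 2.3.** *Let $\Phi$ be a fixed polynomial, $q$ squarefree and $\mathbf a\in\mathbb Z^4$. For some $\delta>0$,*
$$\sum_{\mathbf x\in S(n),\ \mathbf x\equiv\mathbf a\ (q)}\Phi(\mathbf x/N)=\pi^2n\prod_p\sigma_p(q,\mathbf a)\int\Phi\,d\sigma+O(q^Cn^{1-\delta}),$$
*where $\sigma_p(q,\mathbf a)=\lim_t p^{-3t}\#\{\mathbf x\bmod p^t:\ |\mathbf x|^2\equiv n,\ \mathbf x\equiv\mathbf a\bmod(p,q)\}$.*

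*Proof.* For $\Phi=1$ this is classical; see [GP, Proposition 1.5]. So let $\Phi$ be harmonic and homogeneous of degree $l\ge1$. We use Kloosterman's method.

Extract the $n$-th coefficient of $\sum_{\mathbf x\equiv\mathbf a}\Phi(\mathbf x)e(|\mathbf x|^2\alpha)$ on the line $\operatorname{Im}\alpha=1/n$, with the Farey dissection of order $N$. Write $\alpha=b/c+\zeta$, so that $t=(cN|\zeta|)^{-1}\gg1$. Poisson summation turns the series into $(cq)^{-4}\sum_{\mathbf h\ne0}G(b,\mathbf h)I(\mathbf h)$, where
$$G(b,\mathbf h)=\sum_{\mathbf r\bmod cq,\ \mathbf r\equiv\mathbf a\ (q)}e\Big(\frac{b|\mathbf r|^2}c+\frac{\mathbf h\cdot\mathbf r}{cq}\Big),\qquad I(\mathbf h)\ll|\zeta|^{-2}\Big(\frac{Nt|\mathbf h|}q\Big)^le^{-\pi t^2|\mathbf h|^2/2q^2}.$$
Thus $\sum|I(\mathbf h)|\ll q^4c^2N^{2+l}$.

Write $c=c_1c_2$ with $c_1\mid(2q)^\infty$ and $(c_2,2q)=1$. The factor of $G$ modulo $c_1q$ is $O(q^4c_1^2)$. The factor modulo $c_2$ is $c_2^2e(j\bar b/c_2)$ with $j$ independent of $b$. For fixed $c$ and $\zeta$, the inverse $\bar b$ runs over an interval. Completion and Weil's bound give
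$$\sum_bG(b,\mathbf h)e(-bn/c)\ll q^4c_1^3c_2^{5/2}(c_2,n)^{1/2}N^\varepsilon.$$
The arcs have length $O(1/cN)$, so the coefficient is
$$\ll q^4N^{1+l+\varepsilon}\sum_{c_1c_2\le N}c_2^{-1/2}(c_2,n)^{1/2}\ll q^5N^{3/2+l+2\varepsilon}.\qquad∎$$

**Lemma 2.4.** *Let $n$ be admissible for a given linear system. Let $W\le\exp(\mathcal L^{1/2})$ be squarefree and prime to $n$, with all its prime factors in $[\mathcal L^2,\mathcal L^3]$; the value $W=1$ is allowed. For $p\mid W$ let $\mathbf b_p\in\mathbb F_p^4$ be nonzero with $|\mathbf b_p|^2=0$. Put the mass*
$$\frac W{\pi^2\mathfrak S(n)n}\prod_j\Lambda_Q(L_j(\mathbf x))$$
*at $\mathbf x/N$ for each $\mathbf x\in S(n)$ with $\mathbf b_p\cdot\mathbf x=0$ for all $p\mid W$. As $n\to\infty$, this measure tends weakly to the restriction of $\sigma$ to $\{L_1,\dots,L_k>0\}$, uniformly in $W$ and the $\mathbf b_p$.*

*Proof.* For $p\mid W$, the hyperplane $\mathbf b_p^\perp$ is the orthogonal sum of the line through $\mathbf b_p$ and a nondegenerate plane. It therefore contains $p^2+O(p)$ solutions of $|\mathbf x|^2=n$, all nonsingular. It differs from $\mathbf a_j^\perp$ because $p\nmid|\mathbf a_j|^2$, so $O(p)$ of these solutions have $L_j=0$.

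For $p\nmid W$ the unrestricted local density is $1+1_{p\mid n}p^{-1}+O(p^{-2})$. By (1.1), in both cases the proportion of local solutions with $p\mid\prod L_j$ is $O(1/p)$ and bounded away from $1$.

Weight the points by a fixed polynomial $\Phi(\mathbf x/N)>0$, and sift $\prod L_j(\mathbf x)$ by the primes below $Q$. We use the fundamental lemma [FI, Chapter 6], with a small fixed power of $N$ as level. Lemma 2.3 shows that the remainder terms save a power of $N$. After multiplication by $\prod_{p<Q}(1-1/p)^{-k}$, the sifted sum is
$$(1+o(1))\,\pi^2n\,\mathfrak S(n)\prod_{p\mid W}\frac{1+O(1/p)}p\int\Phi\,d\sigma.$$
Here $\sum_{p\mid W}1/p=o(1)$. Polynomials are dense in $C(S^3)$, the measures are positive, and the sets $L_j=0$ have $\sigma$-measure zero. The lemma follows. ∎

For the rest of this section the $\mathbf a_j$ span a plane $\Pi$, so $k\ge2$. Choose a surjection $\mathbf u:\mathbb Z^4\to\mathbb Z^2$ with kernel $\Pi^\perp\cap\mathbb Z^4$. Then $L_j=\ell_j(\mathbf u)$ with pairwise independent integral forms $\ell_j$. Let $\mathbf t_j$ be a primitive vector with $\ell_j(\mathbf t_j)=0$.

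The quadratic space $\Pi^\perp$ is similar to an imaginary quadratic field $K$. After scaling we obtain a linear map $v:\mathbb Z^4\to\mathcal O_K$ vanishing on $\Pi$, a positive integer $E$, and a positive definite integral binary form $g$ such that
$$E|\mathbf x|^2=g(\mathbf u)+|v|^2.$$
The map $(\mathbf u,v)$ is injective. Fix $M$ such that its image contains $M(\mathbb Z^2\times\mathcal O_K)$. We also take $M$ divisible by $(2k+2)!$, by $E$, by the discriminants of $K$ and $g$, and by all $g(\mathbf t_j)$ and $\ell_i(\mathbf t_j)$ $(i\ne j)$. Let $\chi$ be the quadratic character of $K$, regarded modulo $M$. Put
$$m(\mathbf u)=En-g(\mathbf u),\qquad\Delta(\mathbf u)=\prod_j\Lambda(\ell_j(\mathbf u))-\prod_j\Lambda_Q(\ell_j(\mathbf u)).$$
Fix a square $\mathcal B$, centred at the origin and of side $O(N)$, which contains the ellipse $g\le2En$. We choose $C_0$ so that $|\ell_j|\le X/2$ on $\mathcal B$.

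For $(d,M)=1$, let $\rho(d)$ be the proportion of $\mathbf u\bmod d$ with $d\mid m(\mathbf u)$, and put $\lambda(d)=d^{-1/2}(d,n)^{1/2}$. Note that $\sum_{d\ll N}\lambda(d)\ll N^{1/2+\varepsilon}$.

**Lemma 2.5.** *Let $d\ll N$ and $(d,Mr)=1$. Then $\rho(d)\le\tau(d)/d$, and*
$$\#\{\mathbf u\in\mathcal B:\ \mathbf u\equiv\mathbf u_0\ (r),\ d\mid m(\mathbf u)\}=|\mathcal B|\,\rho(d)\,r^{-2}+O(N^{1+\varepsilon}\lambda(d)).$$
*Also $\rho(p)=p^{-1}+O(p^{-2})$ for $p\nmid Mn$.*

*Proof.* Detect $d\mid m(\mathbf u)$ by additive characters and evaluate the binary Gauss sums. This gives
$$\sum_{\mathbf u\bmod d,\ d\mid m(\mathbf u)}e\Big(\frac{\mathbf h\cdot\mathbf u}d\Big)=\sum_{c\mid d,\ (d/c)\mid\mathbf h}\pm\frac dc\sum_{b\bmod c,\ (b,c)=1}e\Big(\frac{Enb+j_c\bar b}c\Big),$$
where $j_c$ depends on $c$ and $\mathbf h$, and vanishes for $\mathbf h=0$. The case $\mathbf h=0$ gives the assertions on $\rho$. By Weil's bound the sum is always $\ll d^{1+\varepsilon}\lambda(d)(d,\mathbf h)^{1/2}$.

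Now complete the sum over $\mathbf u$. Multiplication by $r$ permutes the frequencies and preserves $(d,\mathbf h)$. Moreover
$$\sum_{\mathbf h\ne0,\ |h_i|\le d/2}(d,\mathbf h)^{1/2}\prod_{i=1}^2\min(N,d/|h_i|)\ll Nd^{1+\varepsilon}.$$
After division by $d^2$, this gives the stated error. The zero frequency gives $\rho(d)(|\mathcal B|r^{-2}+O(N))$. ∎

*Remark* 2.1. This estimate is familiar from the circle problem in arithmetic progressions; see [To].

Put $Q'=N^{1/\mathcal L_2^2}$ and $\nu(\mathbf u)=\prod_j\Lambda_Q(\ell_j(\mathbf u))+\prod_j\Lambda_{Q'}(\ell_j(\mathbf u))$. Then $\Delta\ll\mathcal L_2^{2k}\nu$ on $\mathcal B$.

**Lemma 2.6.** *For $d\ll N$ with $(d,M)=1$,*
$$\sum_{\mathbf u\in\mathcal B,\ d\mid m(\mathbf u)}\nu(\mathbf u)\ll N^2\rho(d)\mathcal L_2^C+N^{5/4}\lambda(d).$$
*If we also require that every prime $p<Q'$ dividing $m(\mathbf u)$ divides $Md$, then the first term may be divided by $\mathcal L$.*

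*Proof.* Let $p\nmid Mdn$. The conditions $p\mid\prod\ell_j(\mathbf u)$ and $p\mid m(\mathbf u)$ have densities $k/p+O(p^{-2})$ and $1/p+O(p^{-2})$. They hold together with density $O(p^{-2})$.

Apply an upper bound sieve of level $N^{1/100}$ with these primes, using Lemma 2.5 for the remainders. For the part of $\nu$ involving $\Lambda_D$, remove the first condition for $p<D$. For the second assertion, also remove the second condition for $p<Q'$; this gains $1/\log Q'=\mathcal L_2^2/\mathcal L$. Omitting the primes dividing $Mdn$ costs $O(\mathcal L_2^{k+1})$. ∎

The next lemma is the main step. Let $R=\mathcal L^A$, where $A$ is a sufficiently large constant.

**Lemma 2.7.** *Let $\kappa$ be a function on $\mathbb Z^2$ with $|\kappa|\le1$ and period $q_0$, where $q_0\mid M^\infty$ and $q_0\ll R$. Let $\phi(\mathbf u,t)$ be smooth and supported where $m(\mathbf u)\ge N^2/2R$ and $0<t\le2\sqrt E\,N$. Suppose that $\phi$ and $\phi_1=t\,\partial\phi/\partial t$ are $O(1)$, with gradients $O(R/N)$ in $\mathbf u$. Then*
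$$\sum_d\chi(d)\sum_{\mathbf u:\ d\mid m(\mathbf u)}\kappa(\mathbf u)\phi(\mathbf u,d)\Delta(\mathbf u)\ll N^2\mathcal L^{-1/2}.$$

*Proof.* Put
$$H=\lceil R^{2^k}\rceil,\qquad Y=\frac N{HR^3},\qquad Z=\exp(\mathcal L_2^3),\qquad\eta=\frac1{20\cdot2^k}.$$
Only $d$ prime to $M$ occur.

We shall use the following translation. Let $\mathbf s\equiv0\pmod{q_0d}$ with $|\mathbf s|\ll N/R^2$, and let $G\ll\mathcal L^C$ on the region $m>0$. Then
$$\sum_{d\mid m(\mathbf u)}\kappa(\mathbf u)\phi(\mathbf u,t)G(\mathbf u)=\sum_{d\mid m(\mathbf u)}\kappa(\mathbf u)\phi(\mathbf u,t)G(\mathbf u+\mathbf s)+O\Big(\frac{N^2\rho(d)\mathcal L^C}R\Big).\tag{2.1}$$
Indeed, the substitution $\mathbf u\mapsto\mathbf u+\mathbf s$ preserves $\kappa$ and the congruence, and changes $\phi$ by $O(1/R)$. All the points involved have $m>0$. The same holds for $\phi_1$. Since $\sum_{d\ll N}\rho(d)\ll\mathcal L^2$, these errors are acceptable after summation over $d$.

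Call $d$ *bad* if it has a square factor greater than $R$, or if $d>N/Z$ and $d$ has no prime factor in $(Z,N^\eta]$.

*Case* 1. $d$ is bad.

By Lemma 2.6 these terms contribute
$$\ll N^2\mathcal L_2^C\sum_{d\ll N,\ d\text{ bad}}\frac{\tau(d)}d+N^{7/4+\varepsilon}.$$
The $d$ with a large square factor give $O(\mathcal L^2R^{-1/3})$ in the last sum. Write any other bad $d$ as $d_1d_2$, where the primes of $d_1$ are at most $Z$ and those of $d_2$ exceed $N^\eta$. The terms with $d_1>\sqrt N$ are negligible by Rankin's trick. For each other $d_1$ we have $\tau(d_2)\ll1$, and $d_2$ lies in $O(\log Z)$ dyadic intervals beyond $N^{1/3}$. The sieve gives $\sum1/d_2\ll(\log Z)/\mathcal L$. As $\sum\tau(d_1)/d_1\ll(\log Z)^2$, Case 1 contributes $O(N^2\mathcal L_2^C/\mathcal L)$.

*Case* 2. $d\le N/Z$ and $d$ is not bad.

By telescoping, $\Delta$ is a sum of $k$ products, each having a factor $\Lambda-\Lambda_Q$. At the cost of a factor $O(\mathcal L^k)$, we may replace $\Delta$ by $\prod f_j(\ell_j(\mathbf u))$, with real $|f_j|\le1$ supported in $[1,X]$. After renumbering, $f_1$ satisfies the bound of Lemma 2.1(i).

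Apply (2.1) with $\mathbf s=q_0s\sum_{j\ge2}h_j\mathbf t_j$. Average over $1\le h_j\le H$ and over the $\gg Y/d$ multiples $s$ of $d$ in $(Y,2Y]$. For $j\ge2$, the factor $f_j$ does not depend on $h_j$. By Lemma 2.2(i), the average over $\mathbf h$ is at most $U(\ell_1(\mathbf u),s)^\theta$ in absolute value, where $\theta=2^{1-k}$ and
$$U(t,s)=\mathbb E_{\mathbf h^0,\mathbf h^1}\prod_\epsilon f_1(t+b_\epsilon s)\ge0,\qquad b_\epsilon=q_0\sum_{j\ge2}\ell_1(\mathbf t_j)h_j^{\epsilon_j}.$$

On a line $\ell_1(\mathbf u)=t$, the function $m$ is a quadratic polynomial whose leading coefficient $-g(\mathbf t_1)$ is prime to $d$. It has at most $2p^{\lfloor j/2\rfloor}$ roots modulo $p^j\,\|\,d$. So the line contains $O(N\tau(d)R^{1/2}/d)$ points of $\mathcal B$ with $d\mid m$. The total is therefore
$$\ll\frac{NR^{1/2}\mathcal L^k}Y\sum_{Y<s\le2Y}\tau(s)^2\sum_{|t|\le X/2}U(t,s)^\theta\ll N^2R^{1/2}\mathcal L^C\,(\mathbb E_{t,s}U)^\theta,$$
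by the inequalities of Cauchy and Jensen.

The $b_\epsilon$ are distinct for all but a proportion $O(1/H)$ of the pairs $(\mathbf h^0,\mathbf h^1)$. When they are distinct, apply Lemma 2.2(ii) to the forms $t+b_\epsilon s$ and $s$. This gives
$$\mathbb E_{t,s}U\ll\frac1H+\frac NY\mathcal L^2\|f_1\|_{U^{2^{k-1}}[X]}\ll\frac1H,$$
since $H$ and $N/Y$ are at most fixed powers of $\mathcal L$. As $H^{-\theta}\le R^{-2}$, Case 2 contributes $O(N^2\mathcal L^C/R)$.

*Case* 3. $d>N/Z$ and $d$ is not bad.

Write $d=pq$, where $p$ is the least prime factor of $d$ above $Z$. Then $p\le N^\eta$, $p\nmid q$, and $q\ll N/Z$. For fixed $q$, the prime $p$ runs over all the primes of an interval contained in $(Z,N^\eta]$, none of which divides $q$.

We have $\phi(\mathbf u,pq)=-\int_p^\infty\phi_1(\mathbf u,tq)\,dt/t$. At the cost of a factor $O(\mathcal L)$, it is thus enough to bound
$$\sum_{q\ll N/Z}\Big|\sum_{q\mid m(\mathbf u)}\kappa(\mathbf u)\phi_1(\mathbf u,tq)\Delta(\mathbf u)\sum_{p\in I_q}\chi(p)1_{p\mid m(\mathbf u)}\Big|\tag{2.2}$$
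uniformly in $t$, where $(q,M)=1$ and the $I_q$ are intervals of the same kind.

The prime number theorem for the fixed character $\chi$ gives
$$\sum_{p\in I_q}\chi(p)\rho(p)\ll e^{-c\sqrt{\log Z}}+\mathcal L/Z\ll1/R.$$
So we may replace the innermost sum in (2.2) by
$$\delta_q(\mathbf u)=\sum_{p\in I_q}\chi(p)\big(1_{p\mid m(\mathbf u)}-\rho(p)\big).$$

Since $q\le Y$, we may apply (2.1) with modulus $q$ and $\mathbf s=q_0q\sum_{j=1}^kh_j\mathbf t_j$. Now Lemma 2.2(i) removes *all* the factors in each of the two products forming $\Delta$. By Hölder's inequality, (2.2) is $\ll N^2\mathcal L^C\big(R^{-1}+(\Sigma/N^2)^{1/2^k}\big)$, where
$$\Sigma=\sum_q\mathbb E_{\mathbf h^0,\mathbf h^1}\sum_{\mathbf u\in\mathcal B,\ q\mid m(\mathbf u)}\ \prod_{\epsilon\in\{0,1\}^k}\delta_q(\mathbf u+q_0q\,\mathbf r_\epsilon),\qquad\mathbf r_\epsilon=\sum_jh_j^{\epsilon_j}\mathbf t_j.$$

Expand the product. The term belonging to a tuple of primes $(p_\epsilon)$ is bounded by $1$. It is periodic modulo $r=\operatorname{lcm}(p_\epsilon)\le N^{1/20}$, which is prime to $q$. By Lemma 2.5 its sum over $\mathbf u$ is
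$$\pm|\mathcal B|\rho(q)\prod_{p\mid r}\gamma_p+O(r^2N^{1+\varepsilon}\lambda(q)),$$
where
$$\gamma_p=\mathbb E_{\mathbf u\bmod p}\prod_{\epsilon:\ p_\epsilon=p}\big(1_{p\mid m(\mathbf u+q_0q\mathbf r_\epsilon)}-\rho(p)\big).$$
There are at most $N^{1/20}$ tuples, so the errors add up to $O(N^{7/4})$.

We always have $\gamma_p\ll1/p$, and $\gamma_p=0$ if $p$ occurs only once. Suppose that the $\mathbf r_\epsilon$ are distinct. We claim that then $\gamma_p\ll p^{-2}$.

Let $\mathbf s=q_0q(\mathbf r_\epsilon-\mathbf r_{\epsilon'})$ with $\epsilon\ne\epsilon'$. Since $0<g(\mathbf r_\epsilon-\mathbf r_{\epsilon'})\ll H^2=o(Z)$, we have $p\nmid g(\mathbf s)$. The congruence $m(\mathbf u+\mathbf s)\equiv m(\mathbf u)\pmod p$ therefore defines a line whose direction is $g$-orthogonal to $\mathbf s$, and this direction is not isotropic. On that line $m$ has at most two zeros. So any two of the divisibility conditions in $\gamma_p$ hold together with density at most $2p^{-2}$. Expanding $\gamma_p$ proves the claim.

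The sum of $\prod|\gamma_p|$ over all tuples is thus $O(1/Z)$ if the $\mathbf r_\epsilon$ are distinct, and $O(\mathcal L)$ in any case. They are distinct for all but a proportion $O(1/H)$ of the pairs $(\mathbf h^0,\mathbf h^1)$. Hence $\Sigma\ll N^2\mathcal L^C/H$, and Case 3 contributes $O(N^2\mathcal L^C/R)$.

Taking $A$ large completes the proof. ∎

*Remark* 2.2. The separate treatment of divisors near the square root goes back to Hooley [Ho]. Extracting a prime factor from a long range is a standard device; see for instance [MR].

*Proof of Theorem* 1.1. By Lemma 2.4 with $W=1$, (1.1) and positivity, it suffices to prove that
$$\sum_{\mathbf x\in S(n)}\Phi(\mathbf x/N)\Delta(\mathbf u)=o(N^2)\tag{2.3}$$
for every polynomial $\Phi$. On $S(n)$ we have $|v|^2=m(\mathbf u)$, and $\Delta$ is real. We may therefore take $\Phi(\mathbf x/N)=P(\mathbf u/N)(v/N)^j$ with $P$ a real polynomial and $j\ge0$. The $O(N^\varepsilon)$ points with $v=0$ or $\mathbf u=0$ can be ignored.

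A fixed definite binary form represents $t\ge1$ in $O(\tau(t))$ ways. So for any set of integers $\mathcal E\subseteq[1,En)$, Hölder's inequality gives
$$\sum_{\mathbf u:\ m(\mathbf u)\in\mathcal E}\tau(m(\mathbf u))\,|\Delta(\mathbf u)|\ll N^2\mathcal L^C(|\mathcal E|/N^2)^{1/3}.\tag{2.4}$$
Write $m=m(\mathbf u)=m_0m_1$ with $m_0\mid M^\infty$ and $(m_1,M)=1$. Only $O(N^2R^{-1/2})$ integers $m\le En$ have $m_0>R$. By (2.4) we may assume $m_0\le R$. This leaves $O(\mathcal L_2^C)$ values of $m_0$.

The points above $\mathbf u$ correspond to the $v\in\mathcal O_K$ of norm $m$ in certain classes modulo $M$, and these classes depend only on $\mathbf u\bmod M$. Factor $(v)=\mathfrak a\mathfrak b$ into ideals of norms $m_0$ and $m_1$. For fixed $\mathfrak a$, consider the sum of $(v/|v|)^j$ over the permitted generators of $\mathfrak a\mathfrak b$, as a function of $\mathfrak b$. It is bounded. It is multiplied by $(\alpha/|\alpha|)^j$ when $\mathfrak b$ is multiplied by $\alpha\equiv1\ (\mathrm{mod}^\times M)$. It is therefore a linear combination, with bounded coefficients, of the finitely many Hecke characters $\psi$ modulo $M$ of this infinity type. Thus
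$$\sum_v(v/|v|)^j=\sum_\psi c_\psi(\mathbf u\bmod M,\,m_0)\,a_\psi(m_1),\qquad a_\psi(m_1)=\sum_{\mathrm N\mathfrak b=m_1}\psi(\mathfrak b),$$
with $c_\psi\ll\tau(m_0)\ll\mathcal L_2^C$. Put $\psi'(\mathfrak b)=\psi(\bar{\mathfrak b})$. We treat each $\psi$ separately.

*Case* 1. $\psi\ne\psi'$.

We use a sieve argument of the kind found in [Sh] and [NT]. For inert $p$ we have $a_\psi(p)=0$. For split $p=\mathfrak p\bar{\mathfrak p}\nmid M$ we have
$$|a_\psi(p)|^2=2+(\psi/\psi')(\mathfrak p)+(\psi/\psi')(\bar{\mathfrak p}).$$
The prime ideal theorem for Hecke characters and Cauchy's inequality give
$$\sum_{p<Q'}|a_\psi(p)|/p\le2^{-1/2}\mathcal L_2+O(1).\tag{2.5}$$

Write $m_1=ab$, where $a$ is the part composed of primes below $Q'$. By Rankin's trick and (2.4), we may assume $a\le N^{1/4}$. Landreau's inequality [La] gives
$$|a_\psi(b)|\le\tau(b)\ll\sum_{c\mid b,\ c\le b^{1/9}}\tau(c)^9.$$
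Apply the second part of Lemma 2.6 with $d=ac\le N^{1/2}$. The contribution to (2.3) is
$$\ll\frac{N^2\mathcal L_2^C}{\mathcal L}\sum_a|a_\psi(a)|\rho(a)\sum_c\frac{\tau(c)^{10}}c+N^{7/4}.$$
The primes of $c$ lie in $[Q',N]$, so the sum over $c$ is $O(\mathcal L_2^C)$. By (2.5), the sum over $a$ is $O(\mathcal L^{1/\sqrt2}\mathcal L_2^C)$, where the last factor allows for the primes dividing $n$. The contribution is thus $O(N^2\mathcal L^{-1/4})$.

*Case* 2. $\psi=\psi'$.

Then $j=0$. A Galois-invariant Hecke character of a quadratic field factors through the norm. So $\psi(\mathfrak b)=\xi(\mathrm N\mathfrak b)$ for a Dirichlet character $\xi$ to a fixed modulus $M_1$ with $M\mid M_1\mid M^\infty$.

Choose a smooth $V:(0,\infty)\to[0,1]$ with $V(t)+V(1/t)=1$ and $V(t)=0$ for $t\ge2$. Pairing complementary divisors, we get
$$a_\psi(m_1)=\xi(m_1)\sum_{d\mid m_1}\chi(d)=\xi(m_1)(1+\chi(m_1))\sum_{d\mid m}\chi(d)V\big(d\sqrt{m_0/m}\big).$$
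By (2.4) we may insert the factor $1-V(Rm/N^2)$.

Fix $m_0$. The condition that $m(\mathbf u)$ has this value of $m_0$, and then the value of $c_\psi\,\xi(m_1)(1+\chi(m_1))$, depend only on $\mathbf u\bmod m_0M_1$. After division by $O(\mathcal L_2^C)$, we may apply Lemma 2.7 with $q_0=m_0M_1$ and
$$\phi(\mathbf u,t)=P(\mathbf u/N)\big(1-V(Rm(\mathbf u)/N^2)\big)V\big(t\sqrt{m_0/m(\mathbf u)}\big),$$
extended by zero to $m(\mathbf u)\le0$. Summing over $m_0$, we obtain $O(N^2\mathcal L_2^C\mathcal L^{-1/2})$.

This proves (2.3), and with it Theorem 1.1. ∎

## 3. Proofs of Theorems 1.2–1.3

*Proof of Theorem* 1.2. Put $\Pi_1=\Pi$ and $\Pi_2=\Pi^\perp$. Write $\mathbf y=\mathbf y_1+\mathbf y_2$ for the corresponding decomposition, and let $\mathcal Y_i$ be the projection of $\mathbb Z^4$ to $\Pi_i$. Each $\Pi_i$ is a one-dimensional vector space over an imaginary quadratic field $K_i$, with $|\alpha\mathbf y|=|\alpha||\mathbf y|$. Fix positive integers $M$ and $E$ such that $M\mathcal O_{K_i}\mathcal Y_i\subseteq\mathbb Z^4$, and $E|\mathbf y|^2\in\mathbb Z$ on $\mathcal Y_i$.

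Take $T$ and $\Lambda^*$ from Lemma 2.1(ii) with $s=2k+3$, and put $l=\lceil3(k+1)T\rceil$. By the prime ideal theorem for ray classes, we can choose $l$ elements $\pi\equiv1\pmod M$ in each $\mathcal O_{K_i}$ whose $2l$ norms are distinct primes in $[\mathcal L^2,\mathcal L^3]$ not dividing $En$.

Let $\Gamma_i$ be the set of $2^l$ products obtained by selecting $\pi$ or $\bar\pi$ for each element chosen in $K_i$. All members of $\Gamma_i$ have the same norm $W_i$. Put $W=W_1W_2$. Then
$$\log W\ll T\mathcal L_2=o(T^2).$$

For $\alpha_i\in\Gamma_i$, the map $\mathbf y\mapsto\alpha_1\mathbf y_1+\alpha_2\mathbf y_2$ sends $\mathbb Z^4$ onto a sublattice of index $W$. Modulo $p\mid W_1$, its image is the sum of $\Pi_2$ and an isotropic line in $\Pi_1$, and similarly for $p\mid W_2$. The sublattice is therefore defined by conditions $\mathbf b_p\cdot\mathbf x=0$ as in Lemma 2.4.

Choose small closed parallelograms $B_i\subset\Pi_i\otimes\mathbb R$ such that $B_1+B_2$ lies in the given cone and contains a point of $S^3$ in its interior. We define $B_i$ by bounds on two integral linear forms, with coefficient vectors in $\Pi_i$ that are proportional neither to each other nor to any $\mathbf a_j$. For $\mathbf y\in\mathcal Y_i$ put
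$$F_i(\mathbf y)=1_{B_i}(\mathbf y/N)\prod_{\mathbf a_j\in\Pi_i}\Lambda(\mathbf a_j\cdot\mathbf y).$$
Let $\mathcal S=\{\mathbf y\in\mathbb Z^4:\ W_1|\mathbf y_1|^2+W_2|\mathbf y_2|^2=n\}$, and put
$$J=\mathbb E_{\alpha_1\in\Gamma_1,\ \alpha_2\in\Gamma_2}\sum_{\mathbf y\in\mathcal S}F_1(\alpha_1\mathbf y_1)F_2(\alpha_2\mathbf y_2).$$
Since $\alpha_1\mathbf y_1+\alpha_2\mathbf y_2\in S(n)$, it suffices to show that $J>0$.

Define $F_i^*$ and $J^*$ with $\Lambda^*$ in place of $\Lambda$. Lemmas 2.1(ii) and 2.4 give
$$J^*\gg e^{-kT}n/W.\tag{3.1}$$
With $D_i(\mathbf y)=\mathbb E_{\alpha\in\Gamma_i}(F_i-F_i^*)(\alpha\mathbf y)$, we have
$$J-J^*\ll\mathcal L^k\sum_{\mathbf y\in\mathcal S}\big(|D_1(\mathbf y_1)|+|D_2(\mathbf y_2)|\big).$$
By symmetry we consider only $D_1$.

Put $m_i=E|\mathbf y_i|^2$, so that $W_1m_1+W_2m_2=En$. Then $m_1$ lies in a reduced class modulo $W_2$, and $m_2$ in a reduced class modulo $W_1$. By Cauchy's inequality and Shiu's theorem [Sh], the sum of $\tau(m_1)\tau(m_2)^2$ over these pairs is $O(\mathcal L^Cn/W)$; here we read $\tau(0)$ as $1$. Hence
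$$\Big(\sum_{\mathbf y\in\mathcal S}|D_1(\mathbf y_1)|\Big)^2\ll\frac{\mathcal L^Cn}W\sum_{\mathbf y\in\mathcal R}D_1(\mathbf y)^2.\tag{3.2}$$
Here $\mathcal R$ consists of the points of $\mathcal Y_1$ in a coordinate box of side $O(N/\sqrt{W_1})$ about the origin which satisfy $W_1E|\mathbf y|^2\equiv En\pmod{W_2}$. This congruence has $\prod_{p\mid W_2}(p\pm1)\ll W_2$ solutions, so $|\mathcal R|\ll n/W$.

Expand $D_1^2$ as an average over $\alpha,\alpha'\in\Gamma_1$. The terms with $\alpha=\alpha'$ contribute $O(2^{-l}\mathcal L^Cn/W)$ to the sum over $\mathcal R$.

Let $\alpha\ne\alpha'$. We claim that the forms $\mathbf y\mapsto\mathbf a\cdot\alpha\mathbf y$ and $\mathbf y\mapsto\mathbf a'\cdot\alpha'\mathbf y$ are not proportional for any coefficient vectors $\mathbf a,\mathbf a'$ occurring in $F_1$. Otherwise $\bar\alpha/\bar\alpha'$ would be a rational multiple of the fixed number $\mathbf a'/\mathbf a\in K_1$. For large $n$, its valuations at $\pi$ and $\bar\pi$ would then agree for every chosen $\pi$. But for some $\pi$ they are $1$ and $-1$.

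Thus we have at most $2k+4$ pairwise independent forms. Their determinants are $O(W_1)$, and their values on $\mathcal R$ are $O(N)$. After telescoping, each product contains a factor $\Lambda-\Lambda^*$. Apply Lemma 2.2(ii) in each class modulo $W_2$. The sum over $\mathcal R$ is then $O(W_2n\mathcal L^Ce^{-T^2})$.

From (3.2) we conclude that
$$J-J^*\ll\frac{n\mathcal L^C}W\big(2^{-l}+W^2e^{-T^2}\big)^{1/2}\ll\frac{n\mathcal L^C}We^{-(k+1)T}.$$
As $T\ge\mathcal L^c$, this is of smaller order than (3.1). Hence $J>0$. ∎

*Proof of Theorem* 1.3. In each part we need only check admissibility, that is, solubility modulo $8$ and modulo each odd prime.

(i) For odd $p$, take $x=1$, $y=0$ and solve $z^2+w^2\equiv n-1\pmod p$. Modulo $8$, the choices $x=1$, $y\in\{0,2\}$ and $z,w\in\{0,1\}$ give every class not divisible by $4$. Apply Theorem 1.1 with $\Omega$ the positive part of $S^3$.

(ii) For odd $p$, take $w=0$. The congruence $x^2+y^2+z^2\equiv n\pmod p$ has a nonzero solution. Its solutions are invariant under permutations and sign changes, so they span $\mathbb F_p^3$. One of them therefore has $p\nmid x+3y+5z$. Modulo $8$, take $(x,y,z)=(1,0,0)$ or $(1,1,1)$, and $w\in\{0,2\}$. Again apply Theorem 1.1.

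(iii) Use the forms $x,\ y,\ 2y-x,\ 3y-2x$, the same four forms in $z,w$, and the cone $0<x<y$, $0<z<w$. Modulo $8$ and modulo $3$, the vector $(1,1,1,1)$ works.

For $p\ge5$, let $\mathcal V_p$ be the set of values of $x^2+y^2$ at points of $\mathbb F_p^2$ where none of the four forms vanishes. We need $\mathcal V_p+\mathcal V_p=\mathbb F_p$. The points $(t,t)$ and $(t,2t)$ with $t\ne0$ show that $\mathcal V_5\supseteq\{0,2,3\}$ and $\mathcal V_7\supseteq\mathbb F_7^\times$. For $p\ge11$ and $a\ne0$, the circle $x^2+y^2=a$ has at least $10$ points, and at most $8$ of them lie on the four lines. So $\mathcal V_p\supseteq\mathbb F_p^\times$. In all cases $\mathcal V_p+\mathcal V_p=\mathbb F_p$, and Theorem 1.2 applies. ∎

## 4. Some open conjectures

The results above suggest the following statements, which we are unable to prove.

**Conjecture 4.1.** *Every linear system is prime-suitable, and the formula of Theorem 1.1 holds for it.*

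*Remark* 4.1. The proof of Theorem 1.1 needs two variables that carry no prime condition. The formula remains open for the systems $x,y,z$ and $x,y,z,w$.

**Conjecture 4.2.** *Every sufficiently large $n\equiv4\pmod{24}$ is $x^2+y^2+z^2+w^2$ with $x,y,z,w$ and $x+3y+5z$ all prime.*

*Remark* 4.2. These $n$ are admissible, since modulo an odd prime we may change the sign of $x$ to make $x+3y+5z$ nonzero. The five coefficient vectors do not lie in two orthogonal planes. Our methods also do not reach the conjectures of [S] on square values, because the squares are too sparse for the Gowers-norm estimates used here.
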